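\documentclass[11pt]{amsart}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\E}{\mathbb E}
\newcommand{\SSS}{\mathbb S}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathrm N}
\newcommand{\GL}{\mathrm{GL}}

\title[The growth of iterative constructions of semifields]{The growth of iterative constructions of semifields 2-dimensional over a nucleus}
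\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The known iterative constructions of semifields that are $2$-dimensional over a nucleus give only polynomially many isotopy classes of a given order $N$. We give a construction that yields $N^{\log_2\log_q N-O(1)}$ classes with any prescribed center $\F_q$. Thus Kantor's conjecture on the number of semifields holds in every characteristic already for semifields $2$-dimensional over a nucleus, and in characteristic two the count exceeds that of Kantor and Williams. We then show that this order of growth is optimal for iterative constructions. More precisely, we introduce filtered semifields, which include our examples and the known iterated liftings, and prove that there are at most $N^{O(\log\log N)}$ of them.
\end{abstract}

\maketitle

{\textbf{Keywords}: semifield; iterative construction; nucleus; isotopy; Kantor's conjecture}

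{\textbf{MSC2020}: 12K10; 51E15; 11T71}

\section{Introduction}

A finite semifield is a finite division algebra with identity in which multiplication need not be associative. The first proper examples are due to Dickson~\cite{dickson}. Isotopy classes of semifields correspond to isomorphism classes of semifield planes~\cite{knuth} and to equivalence classes of additive rank-metric codes of maximal size and full distance~\cite{sheekey}.

Kantor~\cite{kantor2003,kantor2006} conjectured that the number of isotopy classes of semifields of order $N$ is not bounded by a polynomial in $N$. For even $N$ this follows from the work of Kantor and Williams~\cite{kw} and Kantor~\cite{kantor2003}. They use towers of field extensions of odd degree, and the exponent of $N$ in their counts is at most $\log_3\log_2N$. For odd $N$, the lower bounds in the literature are smaller than $N$; see~\cite{gk2023,gk2024,ksz}.

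Recently, K\"olsch, Santonastaso and Zhou~\cite{ksz} approached the conjecture through an iterative construction. Like the older construction of Hiramine, Matsumoto and Oyama~\cite{hmo}, it produces semifields that are $2$-dimensional over a nucleus. They obtain $N^{1/2-o(1)}$ isotopy classes, and they suggest that the large nucleus is a reason why the count is not higher. This leaves two questions. Is the number of semifields $2$-dimensional over a nucleus polynomially bounded? And how many such semifields can an iterative construction produce?

Our first result answers the first question in the negative.

\begin{theorem}\label{th:main-lower}
Let $q$ be a prime power, let $h\geq1$, and put $n=2^h$ and $N=q^{2n}$. There are at least
\[
\frac{N^{h-4}}{n}
\]
pairwise non-isotopic semifields of order $N$ with right nucleus of order $q^n$ and center of order $q$.
\end{theorem}

Since $h=\log_2\log_qN-1$, this proves Kantor's conjecture in odd characteristic. For $q=2$ the exponent is asymptotically $\log_23$ times the largest exponent in~\cite{kantor2003,kw}. The center may be arbitrarily large.

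For the second question we need a notion that covers iterative constructions in general. Each step of a lifting leaves behind a subspace of the spread set on which the Chevalley--Warning theorem is sharp. We call a semifield \emph{$c$-filtered} if such subspaces occur at all scales, up to a factor $c$ (Definition~\ref{def:filtered}). The semifields of Theorem~\ref{th:main-lower} are $2$-filtered. Those obtained by iterating the construction of~\cite{ksz} are $c$-filtered with $c$ depending only on the order of the initial semifield. Let $\Omega(n)$ denote the number of prime factors of $n$, counted with multiplicity.

\begin{theorem}\label{th:main-upper}
Let $q$ be a prime power, let $n,c\geq2$ be integers, and put $N=q^{2n}$. Among the semifields of order $N$ with $\F_{q^n}$ in the right nucleus and $\F_q$ in the center, at most
\[
N^{400\,c\,\Omega(n)}
\]
isotopy classes are $c$-filtered. In particular, for fixed $c$ and $n=2^h\to\infty$, the number of these classes is $N^{\Theta(h)}=N^{\Theta(\log\log_qN)}$, uniformly in $q$.
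\end{theorem}

Our construction combines two earlier ideas. The underlying spread set comes from repeated quadratic extensions, in the spirit of~\cite{hmo}. We perturb it by alternating trace terms modelled on those of Kantor and Williams~\cite{kw}. Their argument relies on the identity $\Tr(x^2)=\Tr(x)^2$, which confines it to characteristic two. Here the norm of a quadratic extension takes over the role of the square.

Section~\ref{sec:prelim} fixes the notation. The construction and its nuclei are treated in Section~\ref{sec:construction}, and Theorem~\ref{th:main-lower} is proved in Section~\ref{sec:isotopy}. Section~\ref{sec:upper} introduces filtered semifields and proves Theorem~\ref{th:main-upper}. In Section~\ref{sec:newness} we compare with the known families and say what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Semifields}

We refer to~\cite{lp} for the definitions of presemifields, isotopy, the nuclei and the center. Throughout the paper, $q$ is a power of a prime $p$ and
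\[
\K=\F_{q^n},\qquad N=q^{2n}.
\]
By a \textbf{spread set} in $M_2(\K)$ we mean an $\F_q$-subspace $\C\subseteq M_2(\K)$ of dimension $2n$ whose nonzero elements are nonsingular. For $0\neq u_0\in\C$, the set $\C u_0^{-1}$ contains the identity and is the set of left multiplications of a semifield $\SSS(\C)$ on $\K^2$. Its isotopy class depends only on $\C$. Up to isotopy, the semifields $\SSS(\C)$ are precisely the semifields of order $N$ with $\K$ in the right nucleus and $\F_q$ in the center.

We use the following standard facts.

\begin{proposition}[see {\cite[Theorem~7]{lp}} and {\cite[Propositions~3 and~5]{sheekey}}]\label{prop:standard}
Let $\C,\C'$ be spread sets in $M_2(\K)$, and let $0\neq u_0\in\C$.
\begin{enumerate}[\rm(i)]
\item The centralizer $\mathcal Z$ of $\C u_0^{-1}$ in $\End_{\F_p}(\K^2)$ is a field isomorphic to the right nucleus of $\SSS(\C)$. The center of $\SSS(\C)$ is isomorphic to $\{z\in\mathcal Z: z\C\subseteq\C\}$.
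\item Suppose that $\SSS(\C)$ and $\SSS(\C')$ have right nucleus $\K$. Then they are isotopic if and only if
\[
\C'=X\,\C^\rho\,Y
\]
for some $X,Y\in\GL_2(\K)$ and $\rho\in\Aut(\K)$.
\end{enumerate}
\end{proposition}

\subsection{Towers of quadratic extensions}\label{subsec:towers}

Suppose that $n=2^h$ with $h\geq1$. The subfields of $\K$ containing $\F_q$ form a chain
\[
\K=\K_0\supset\K_1\supset\cdots\supset\K_h=\F_q,
\qquad [\K_j:\K_{j+1}]=2.
\]
Put $T_j=\Tr_{\K/\K_j}$, so that $T_0$ is the identity. For $0\leq j\leq h-1$, let $\sigma_j$ be the nontrivial automorphism of $\K_j/\K_{j+1}$, and put $\N_j(x)=xx^{\sigma_j}\in\K_{j+1}$ for $x\in\K_j$. We fix elements
\begin{align*}
\omega_j&\in\K_j^\times &&\text{with }\ \omega_j+\omega_j^{\sigma_j}=0 &&(0\leq j\leq h-1),\\
\eta_j&\in\K_{j-1}\setminus\K_j && &&(1\leq j\leq h-1),\\
\tau&\in\K_{h-1} &&\text{with }\ \tau+\tau^{\sigma_{h-1}}\neq0 .
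\end{align*}
Such elements exist in every characteristic.

\section{An iterative construction via trace maps}\label{sec:construction}

In this section and the next, $n=2^h$ and the notation is that of Subsection~\ref{subsec:towers}.

\subsection{The spread set}

Define $\varphi:\K\to\K$ by
\[
\varphi(b)=\tau\,T_{h-1}(b)^{\sigma_{h-1}}+\sum_{j=1}^{h-1}\omega_j\eta_j\,T_j(\eta_jb)^{\sigma_j}.
\]
Let
\[
\zeta=(\zeta_1,\ldots,\zeta_h)\in\K^h,\qquad \xi=(\xi_1,\ldots,\xi_h)\in\K^h
\]
be arbitrary. For $b,d\in\K$, put
\begin{align*}
\alpha(b,d)&=\omega_0d^{\sigma_0}+\sum_{j=1}^h\zeta_jT_j(b),\\
\beta(b,d)&=\varphi(b)+\sum_{j=1}^h\bigl(\xi_jT_j(b)-T_j(\zeta_jd+\xi_jb)\bigr),
\end{align*}
and define
\begin{equation}\label{eq:spreadset}
\C_{\zeta,\xi}=\bigl\{u(b,d):b,d\in\K\bigr\},
\qquad
u(b,d)=\begin{pmatrix}\alpha(b,d)&-\beta(b,d)\\ b&d\end{pmatrix}.
\end{equation}
The maps $\alpha$ and $\beta$ are $\F_q$-linear. Hence $\C_{\zeta,\xi}$ is an $\F_q$-subspace of $M_2(\K)$ of dimension $2n$.

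For given $b,d\in\K$ we write
\[
b_j=T_j(b)\quad(0\leq j\leq h),
\qquad
e_0=d,\qquad e_j=T_j(\eta_jb)\quad(1\leq j\leq h-1).
\]
For $1\leq j\leq h-1$, transitivity of the trace gives
\[
b_j=\Tr_{\K_{j-1}/\K_j}(b_{j-1}),\qquad e_j=\Tr_{\K_{j-1}/\K_j}(\eta_jb_{j-1}).
\]
Since $\{1,\eta_j\}$ is a basis of $\K_{j-1}$ over $\K_j$, it follows that
\begin{equation}\label{eq:coordinates}
b_{j-1}=0\iff b_j=e_j=0\qquad(1\leq j\leq h-1).
\end{equation}

The key point is that the parameters $\zeta$ and $\xi$ disappear when the traces of the determinant are examined in the right order.

\begin{lemma}\label{lem:traces}
Let $D=\det u(b,d)$.
\begin{enumerate}[\rm(i)]
\item We have $T_h(D)=(\tau+\tau^{\sigma_{h-1}})\,\N_{h-1}(b_{h-1})$.
\item If $0\leq i\leq h-1$ and $b_i=0$, then $T_i(D)=\omega_i\N_i(e_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $z_j=\zeta_jd+\xi_jb$. Expanding $D=\alpha(b,d)d+\beta(b,d)b$, we obtain
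\[
D=\sum_{j=0}^hD_j+\sum_{j=1}^hP_j,
\]
where
\[
D_0=\omega_0\N_0(d),\qquad
D_j=b\,\omega_j\eta_je_j^{\sigma_j}\quad(1\leq j\leq h-1),\qquad
D_h=b\,\tau b_{h-1}^{\sigma_{h-1}},
\]
and
\[
P_j=T_j(b)\,z_j-b\,T_j(z_j).
\]

We first consider $P_j$. Since $T_j$ is $\K_j$-linear, $T_j(P_j)=0$. Hence $T_i(P_j)=0$ for all $i\geq j$. For $i<j$ we have $\K_j\subseteq\K_i$, so
\[
T_i(P_j)=b_jT_i(z_j)-b_iT_j(z_j).
\]
This vanishes if $b_i=0$, because then $b_j=0$ as well. Therefore the $P_j$ contribute nothing in either (i) or (ii).

We now consider $D_j$. For $0\leq j\leq h-1$ we have
\[
T_j(D_j)=\omega_j\N_j(e_j).
\]
As $\N_j(e_j)\in\K_{j+1}$ and $\omega_j$ has trace zero over $\K_{j+1}$, we get $T_i(D_j)=0$ for all $i>j$. Moreover,
\[
T_h(D_h)=\Tr_{\K_{h-1}/\K_h}\bigl(\tau\N_{h-1}(b_{h-1})\bigr)
=(\tau+\tau^{\sigma_{h-1}})\N_{h-1}(b_{h-1}).
\]
This proves (i).

Finally, let $i<j\leq h$. Then $D_j$ is the product of $b$ with an element of $\K_{j-1}\subseteq\K_i$, so $T_i(D_j)=0$ whenever $b_i=0$. In that case only $D_i$ contributes to $T_i(D)$, which proves (ii).
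\end{proof}

\begin{theorem}\label{th:spreadset}
For all $\zeta,\xi\in\K^h$, the set $\C_{\zeta,\xi}$ is a spread set. Equivalently,
\[
(b,d)\star(x,y)=\bigl(\alpha(b,d)x-\beta(b,d)y,\ bx+dy\bigr)
\]
is a presemifield multiplication on $\K^2$.
\end{theorem}

\begin{proof}
Suppose that $\det u(b,d)=0$. By Lemma~\ref{lem:traces}(i), we have $b_{h-1}=0$. If $b_i=0$ for some $1\leq i\leq h-1$, then Lemma~\ref{lem:traces}(ii) gives $e_i=0$, and so $b_{i-1}=0$ by~\eqref{eq:coordinates}. By descending induction, $b=b_0=0$. Now Lemma~\ref{lem:traces}(ii) with $i=0$ gives $d=0$.
\end{proof}

\begin{remark}\label{rem:why}
In the constructions of~\cite{hmo,ksz}, the data chosen at a given step lie in the field reached at that step. The degrees of these fields grow geometrically, so the total number of choices is polynomial in $N$. In~\eqref{eq:spreadset}, as in~\cite{kw}, every step of the tower contributes parameters from the largest field.
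\end{remark}

\subsection{The right nucleus and the center}

Let $G_j=\Gal(\K/\K_j)$. This is a cyclic group of order $2^j$, and $T_j=\sum_{g\in G_j}g$. For $1\leq j\leq h$, fix a generator $g_j$ of $G_j$. Then $g_j\in G_l$ if and only if $l\geq j$. Recall that distinct automorphisms of $\K$ are linearly independent over $\K$.

\begin{theorem}\label{th:nuclei}
If $\zeta_h\neq0$, then $\SSS(\C_{\zeta,\xi})$ has right nucleus $\K$ and center $\F_q$.
\end{theorem}

\begin{proof}
Put $\C=\C_{\zeta,\xi}$, and let $\lambda\in\K$ satisfy $\lambda\C\subseteq\C$. A matrix in $\C$ is determined by its second row, so $\lambda u(b,0)=u(\lambda b,0)$. Hence
\[
\sum_{j=1}^h\zeta_jT_j(\lambda b)=\lambda\sum_{j=1}^h\zeta_jT_j(b)
\qquad\text{for all }b\in\K.
\]
Comparing the coefficients of $b^{g_h}$ gives $\zeta_h\lambda^{g_h}=\zeta_h\lambda$. Therefore
\begin{equation}\label{eq:scalars}
\{\lambda\in\K:\lambda\C\subseteq\C\}=\F_q.
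\end{equation}

The field $\mathcal Z$ of Proposition~\ref{prop:standard}(i) contains $\K$, and $\K^2$ is a vector space over it. Thus either $\mathcal Z=\K$ or $|\mathcal Z|=N$. In the second case,
\[
\C u_0^{-1}\subseteq\End_{\mathcal Z}(\K^2)=\mathcal Z,
\]
and equality holds by cardinality. Then $\K\C=\C$, contrary to~\eqref{eq:scalars}. Hence $\mathcal Z=\K$, and the center is $\F_q$ by~\eqref{eq:scalars}.
\end{proof}

\section{The isotopy issue}\label{sec:isotopy}

An isotopy class contains only polynomially many spread sets in $M_2(\K)$. It is therefore enough to decide when two of our spread sets are equal.

\begin{lemma}\label{lem:distinct}
We have $\C_{\zeta,\xi}=\C_{\zeta',\xi'}$ if and only if $\zeta=\zeta'$ and $\xi_j-\xi_j'\in\K_j$ for all $1\leq j\leq h$.
\end{lemma}

\begin{proof}
The two sets are equal if and only if their maps $\alpha$ and $\beta$ coincide. If $\kappa\in\K_j$, then $\kappa T_j(b)-T_j(\kappa b)=0$, so the stated condition is sufficient.

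Conversely, suppose that the maps coincide. Put $\mu_j=\zeta_j-\zeta_j'$ and $\nu_j=\xi_j-\xi_j'$. Taking $d=0$, we get
\[
\sum_{l=1}^h\mu_lT_l(b)=0,
\qquad
\sum_{l=1}^h\bigl(\nu_lT_l(b)-T_l(\nu_lb)\bigr)=0
\]
for all $b\in\K$. The coefficients of $b^{g_j}$ give
\[
\sum_{l=j}^h\mu_l=0,
\qquad
\sum_{l=j}^h\bigl(\nu_l-\nu_l^{g_j}\bigr)=0
\qquad(1\leq j\leq h).
\]
The first equations force $\mu_1=\cdots=\mu_h=0$. For the second we use descending induction on $j$. If $\nu_l\in\K_l$ for all $l>j$, then these elements are fixed by $g_j$. Hence $\nu_j=\nu_j^{g_j}$, that is, $\nu_j\in\K_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main-lower}]
Put $Q=|\K|=q^n$. We have
\[
\prod_{j=1}^h|\K_j|=q^{n/2+n/4+\cdots+1}=\frac Qq.
\]
By Lemma~\ref{lem:distinct}, the number of distinct sets $\C_{\zeta,\xi}$ with $\zeta_h\neq0$ is
\[
(Q-1)Q^{h-1}\cdot\frac{Q^h}{Q/q}=q(Q-1)Q^{2h-2}.
\]
By Theorems~\ref{th:spreadset} and~\ref{th:nuclei}, each of them defines a semifield of order $N$ with right nucleus $\K$ and center $\F_q$.

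For $\lambda\in\K^\times$, the pairs $(X,Y)$ and $(\lambda X,\lambda^{-1}Y)$ act in the same way on spread sets. Hence, by Proposition~\ref{prop:standard}(ii), an isotopy class contains at most
\[
\frac{|\GL_2(\K)|^2}{Q-1}\,|\Aut(\K)|
=(Q^2-1)^2Q^2(Q-1)\,n\log_pq
<Q^6(Q-1)\,nq
\]
of these sets. The number of isotopy classes is therefore at least $Q^{2h-8}/n=N^{h-4}/n$.
\end{proof}

\begin{corollary}\label{cor:kantor}
Let $p$ be a prime and let $r$ be a positive integer. If $2^{r+6}$ divides $m$, then there are more than $(p^m)^r$ pairwise non-isotopic semifields of order $p^m$ that are $2$-dimensional over a nucleus.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{th:main-lower} with $h=r+5$ and $q=p^{m/2^{h+1}}$, and note that $n<N$.
\end{proof}

\section{An upper bound for iterative constructions}\label{sec:upper}

From now on $n$ is arbitrary. Dimensions are taken over $\F_q$ unless another field is indicated.

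\subsection{Filtered semifields}\label{subsec:filtered}

Let $\C$ be a spread set in $M_2(\K)$, and let $U\subseteq\C$ be a subspace of dimension $2k$. The determinant is an $\F_q$-quadratic map on $U$ without nontrivial zeros. By the Chevalley--Warning theorem, its values span a subspace of $\K$ of dimension at least $k$. We are interested in the cases of equality.

\begin{definition}\label{def:filtered}
An integer $j$ with $1\leq j\leq n$ is a \textbf{level} of $\C$ if there are a subspace $U\subseteq\C$ of codimension $2j$ and a subspace $Y\subseteq\K$ of codimension $j$ such that $\det u\in Y$ for all $u\in U$.

Let $c\geq2$ be an integer. We call $\C$, and every semifield isotopic to $\SSS(\C)$, \textbf{$c$-filtered} if for each $1\leq k\leq n$ there is a level $j$ with $k\leq j\leq ck$.
\end{definition}

The levels are unchanged by the equivalences in Proposition~\ref{prop:standard}(ii). Since $n$ is always a level, every spread set in $M_2(\F_{q^t})$ is $\max\{2,t\}$-filtered.

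\begin{proposition}\label{prop:ours-filtered}
The spread sets $\C_{\zeta,\xi}$ are $2$-filtered.
\end{proposition}

\begin{proof}
Let $1\leq i\leq h$, and put $j=[\K_i:\F_q]=2^{h-i}$. The subspace $\{u(b,d):b_{i-1}=0\}$ has codimension $2j$. By Lemma~\ref{lem:traces} and~\eqref{eq:coordinates}, its determinants lie in $\ker T_i$, which has codimension $j$. Hence all of $1,2,4,\ldots,n$ are levels.
\end{proof}

We next show that the property is preserved by lifting. Let $n=ts$, let $\E=\F_{q^t}$, and let $\C_0$ be a spread set in $M_2(\E)$. We call $\C$ a \textbf{lifting of $\C_0$ of degree $s$} if there are an $\F_q$-linear surjection $\pi:\C\to\C_0$ and a nonzero $\E$-linear map $\ell:\K\to\E$ such that
\begin{equation}\label{eq:lifting}
\ell(\det u)=\det\pi(u)\qquad\text{for all }u\in\C.
\end{equation}
This identity is the mechanism behind both~\cite{hmo}, where $s=2$, and~\cite{ksz}.

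We recall the latter construction. Let $\LL=\F_{q^{2t}}$, let $\sigma$ generate $\Gal(\LL/\E)$, and write $\N(a)=aa^\sigma$. Identify $\C_0$ with a set of $\E$-linear maps $z\mapsto az+a'z^\sigma$ of $\LL$. Such a map has determinant $\N(a)-\N(a')$. Let $G\in\E[Y]$ be monic and irreducible of degree $s\geq2$, and choose $\eta\in\LL$ with $\N(\eta)=(-1)^sG(0)$. Put $R=\LL[X;\sigma]$. The lifted spread set is
\[
\Phi_{G,\eta}(\C_0)=\Bigl\{a+\sum_{l=1}^{s-1}a_lX^l+\frac{a'}{\eta}X^s:\ (a,a')\in\C_0,\ a_l\in\LL\Bigr\}
\subseteq R/RG(X^2)\cong M_2(\K).
\]

\begin{proposition}\label{prop:liftings}
Let $\C_0$ be $c$-filtered.
\begin{enumerate}[\rm(i)]
\item Every lifting of $\C_0$ of degree $s$ is $\max\{c,s\}$-filtered.
\item The spread set $\Phi_{G,\eta}(\C_0)$ is $c$-filtered, whatever the degree of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) If $U\subseteq\C_0$ and $Y\subseteq\E$ exhibit a level $j$ of $\C_0$, then $\pi^{-1}(U)$ and $\ell^{-1}(Y)$ exhibit the same level of $\C$. This settles the values $k\leq t$. For $k>t$, the level $n$ satisfies $k\leq n\leq sk$.

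(ii) Let $\theta\in\K$ be the image of $X^2$. It is a root of $G$. Let $f=f_0(X^2)+f_1(X^2)X\in R$ have degree at most $s$. The determinant of its image in $M_2(\K)$ is its reduced norm $\nu_f(\theta)$, where
\[
\nu_f(Y)=f_0(Y)f_0^\sigma(Y)-Yf_1(Y)f_1^\sigma(Y)\in\E[Y].
\]
We have $\deg\nu_f\leq\deg f$. If $a_0$ and $a_s$ are the coefficients of $1$ and $X^s$ in $f$, then the coefficients of $1$ and $Y^s$ in $\nu_f$ are $\N(a_0)$ and $(-1)^s\N(a_s)$.

Let $\ell:\K\to\E$ extract the coefficient of $1$ in the basis $1,\theta,\ldots,\theta^{s-1}$. Then $\ell(\theta^s)=-G(0)$. For $f\in\Phi_{G,\eta}(\C_0)$ we obtain
\[
\ell(\nu_f(\theta))=\N(a)-(-1)^sG(0)\N(a'/\eta)=\N(a)-\N(a').
\]
So~\eqref{eq:lifting} holds, and the values $k\leq t$ are settled as in (i).

For $1\leq i\leq s$, the elements $\sum_{l=1}^{s-i}a_lX^l$ form a subspace of codimension $2ti$. Their determinants lie in $\langle\theta,\ldots,\theta^{s-i}\rangle_\E$, which has codimension $ti$. Hence $t,2t,\ldots,st$ are levels. For $t<k\leq n$, one of them lies between $k$ and $2k$.
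\end{proof}

In particular, start from any semifield of order $q^{2t}$, and apply any sequence of liftings from~\cite{ksz} and of arbitrary liftings of degree at most $s$. The result is $\max\{2,t,s\}$-filtered.

\subsection{Almost invariant subspaces}

Put $V=M_2(\K)$, so that $|V|=N^2$. For $\F_q$-subspaces $A,B\subseteq V$, let
\[
\dist(A,B)=\dim(A+B)-\dim(A\cap B).
\]
This is a metric, and it is invariant under multiplication by elements of $\K^\times$. We first show that a level forces a spread set to be almost invariant under many scalars.

\begin{lemma}\label{lem:level}
If $j$ is a level of $\C$, then there is a $j$-dimensional subspace $\Theta\subseteq\K$ such that
\[
\dist(\C,\theta\C)\leq12j\qquad\text{for all }0\neq\theta\in\Theta.
\]
\end{lemma}

\begin{proof}
Let $U$ and $Y$ be as in Definition~\ref{def:filtered}, and put
\[
\Lambda=\{\lambda\in\K:\Tr_{\K/\F_q}(\lambda Y)=0\}.
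\]
Then $\dim\Lambda=j$. Fix $0\neq\lambda_0\in\Lambda$, and put $\Theta=\lambda_0^{-1}\Lambda$. The $\K$-bilinear form
\[
\langle u,v\rangle=\det(u+v)-\det u-\det v
\]
on $V$ is nondegenerate in every characteristic. Hence so is the $\F_q$-bilinear form $\Tr_{\K/\F_q}(\lambda_0\langle u,v\rangle)$. The orthogonal complement $U^\perp$ with respect to the latter has dimension $4n-(2n-2j)=2n+2j$.

For $u,v\in U$ we have $\langle u,v\rangle\in Y$. Therefore $\theta U\subseteq U^\perp$ for every $\theta\in\Theta$. As $1\in\Theta$, it follows that, for $\theta\neq0$,
\[
\dim(\C\cap\theta\C)\geq\dim(U\cap\theta U)\geq2(2n-2j)-(2n+2j)=2n-6j.
\]
This gives the assertion.
\end{proof}

The next lemma replaces an almost invariant subspace by a nearby invariant one. Its first part is a special case of Kronecker's normal form for matrix pencils, and we include the short proof. For related results on group actions, see~\cite{kp}.

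Let $\LL\subset\LL'=\LL(\theta)$ be subfields of $\K$ containing $\F_q$, with $[\LL':\LL]=s\geq2$. A \textbf{chain of length $l$} is a subspace $\langle x,\theta x,\ldots,\theta^{l-1}x\rangle_\LL$ with $x\in V$.

\begin{lemma}\label{lem:rounding}
Let $A\subseteq V$ be an $\LL$-subspace, and put $g=\dim_\LL(A+\theta A)-\dim_\LL A$.
\begin{enumerate}[\rm(i)]
\item The space $A$ is the sum of an $\LL'$-subspace $W$ and at most $g$ chains, each of length less than $s$.
\item There is an $\LL'$-subspace $A'\supseteq W$ such that
\[
\dim_{\LL'}(A'/W)\leq g,
\qquad
\dist(A,A')\leq\tfrac12\,g\,[\LL':\F_q].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A chain of length at least $s$ is an $\LL'$-subspace and can be absorbed into $W$. So we may ignore the condition on the lengths.

We use induction on $\dim A$. If $g=0$, take $W=A$. Otherwise $A_1=A\cap\theta^{-1}A$ has $\LL$-codimension $g$ in $A$, and $A_1+\theta A_1\subseteq A$. Hence
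\[
g_1=\dim_\LL(A_1+\theta A_1)-\dim_\LL A_1\leq g.
\]
By induction, $A_1$ is the sum of an $\LL'$-subspace $W$ and at most $g_1$ chains. Lengthening each chain by one gives $A_1+\theta A_1$. This space has $\LL$-codimension $g-g_1$ in $A$, so adding $g-g_1$ chains of length one gives $A$.

(ii) Let the chains have initial vectors $x_i$ and lengths $l_i$, and put
\[
A'=W+\sum_{l_i>s/2}\LL'x_i.
\]
Then $\dim_{\LL'}(A'/W)\leq g$. Moreover,
\[
\dim_\LL\frac{A+A'}{A}\leq\sum_{l_i>s/2}(s-l_i),
\qquad
\dim_\LL\frac{A}{A\cap A'}\leq\sum_{l_i\leq s/2}l_i.
\]
The sum of the two right-hand sides is at most $gs/2$. Multiplying by $[\LL:\F_q]$ gives the bound on the distance.
\end{proof}

\subsection{Proof of the upper bound}

The idea is to approximate a filtered spread set by subspaces that are linear over larger and larger subfields. We let the degree grow by a factor of at least three at each step, which prevents the errors from accumulating.

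\begin{proof}[Proof of Theorem~\ref{th:main-upper}]
Let $\C$ be $c$-filtered. We construct subfields
\[
\F_q=\LL_0\subset\LL_1\subset\cdots\subset\LL_r\subseteq\K,
\qquad k_i=[\LL_i:\F_q],
\]
and $\LL_i$-subspaces $A_i\subseteq V$ such that $A_0=\C$ and
\begin{equation}\label{eq:invariant}
\dist(\C,A_i)\leq54\,c\,k_i.
\end{equation}
We stop as soon as $[\K:\LL_r]\leq2$.

Suppose that $\LL_i$ and $A_i$ have been constructed and that $[\K:\LL_i]\geq3$. Then $2k_i+1\leq3k_i\leq n$, so $\C$ has a level $j$ with
\[
2k_i<j\leq3ck_i.
\]
The elements of $\K$ of degree at most two over $\LL_i$ form a subfield of dimension at most $2k_i$. Hence the space $\Theta$ of Lemma~\ref{lem:level} contains an element $\theta_i$ of degree at least three over $\LL_i$. Put $\LL_{i+1}=\LL_i(\theta_i)$, so that $k_{i+1}\geq3k_i$. Let
\[
g_i=\dim_{\LL_i}(A_i+\theta_iA_i)-\dim_{\LL_i}A_i.
\]
By the triangle inequality, Lemma~\ref{lem:level} and~\eqref{eq:invariant},
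\[
2g_ik_i=\dist(A_i,\theta_iA_i)\leq2\dist(\C,A_i)+\dist(\C,\theta_i\C)\leq108ck_i+36ck_i.
\]
Thus $g_i\leq72c$. Let $A_{i+1}$ be the $\LL_{i+1}$-subspace obtained from $A_i$ by Lemma~\ref{lem:rounding}(ii). Then
\[
\dist(\C,A_{i+1})\leq54ck_i+36ck_{i+1}\leq54ck_{i+1}.
\]
So~\eqref{eq:invariant} holds for $i+1$, and the construction continues.

We now count the possibilities for $\C=A_0$, working backwards. We have $r\leq\Omega(n)$, so there are at most $N$ choices for $r$. There are at most $N$ choices for each $\theta_i$, and these determine the fields $\LL_i$. Since $\dim_{\LL_r}V\leq8$, there are at most $|V|^8=N^{16}$ choices for $A_r$.

Given $A_{i+1}$, Lemma~\ref{lem:rounding} shows that $A_i$ is determined by the following data.
\begin{itemize}
\item An $\LL_{i+1}$-subspace $W\subseteq A_{i+1}$ of codimension at most $72c$ over $\LL_{i+1}$. It is cut out by $72c$ linear functionals on $V$, possibly zero, and there are $N^2$ choices for each.
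\item A list of $72c$ chains, possibly zero. Each is given by an initial vector and a length less than $n$, so there are at most $N^3$ choices for each.
\end{itemize}
This gives at most $N^{360c}$ possibilities for $A_i$. Altogether, the number of $c$-filtered spread sets is at most
\[
N^{17+(360c+1)\Omega(n)}\leq N^{400\,c\,\Omega(n)}.
\]
This also bounds the number of isotopy classes.

For $n=2^h$ we have $\Omega(n)=h$. The matching lower bound follows from Theorem~\ref{th:main-lower} and Proposition~\ref{prop:ours-filtered}.
\end{proof}

\section{Newness of the construction and open problems}\label{sec:newness}

To our knowledge, each previously published family of semifields $2$-dimensional over a nucleus has only polynomially many members of order $N$ up to isotopy. This includes the families in~\cite{empt,mp,sheekey} and, by Remark~\ref{rem:why}, their iterated liftings in the sense of~\cite{hmo,ksz}. A Knuth orbit contains at most six isotopy classes. Hence, as $h\to\infty$, all but a vanishing proportion of the classes in Theorem~\ref{th:main-lower} lie outside the Knuth orbits of these families. The constructions of~\cite{kantor2003,kw} need characteristic two and a field extension of odd degree greater than one. They therefore do not apply to the orders $p^{2^{h+1}}$, even for $p=2$.

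Theorem~\ref{th:main-upper} concerns filtered semifields only. For all semifields $2$-dimensional over a nucleus, we know no upper bound better than $N^{O(\log N)}$, which comes from counting subspaces of $M_2(\K)$. The theorem shows that a family growing faster than $N^{O(\log\log N)}$ must contain spread sets with arbitrarily large ratios between consecutive levels. We do not know whether such a family exists. Our construction also depends on quadratic extensions, and its members are not claimed to be isotopic to commutative semifields. It leaves open whether, for odd $p$, there are superpolynomially many semifields of order $p^m$ with $m$ odd, or superpolynomially many commutative semifields.

\end{document}
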